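\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\renewcommand{\mod}{\mathsf{mod}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\Kb}{\mathsf{K}^{\rm b}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\silt}{\operatorname{silt}}
\newcommand{\Lo}{\otimes^{\mathbf L}_\Lambda}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
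\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Silting complexes over preprojective algebras]{Classifying silting complexes over preprojective algebras of non-Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the silting complexes over the complete preprojective algebra of any connected non-Dynkin graph without loops. They correspond bijectively to the elements of $B\times\Z$, where $B$ is the braid group of the graph, and all of them are tilting. This extends the classification of Aihara and Mizuno from Dynkin graphs to all graphs without loops, and answers a question of Kimura and Mizuno. We also classify the length hearts and the spherical objects of the associated 2-Calabi--Yau category.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
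The derived equivalences of a ring are governed by its tilting complexes \cite{R}, but a complete list of these is rarely available. For the preprojective algebra $\La$ of a Dynkin graph $\Delta$, Aihara and Mizuno \cite{AM} found one: the basic tilting complexes correspond bijectively to the elements of the braid group of the folded graph, and each has endomorphism algebra $\La$.

Later work has refined the Dynkin case. Mizuno and Yang \cite{MY} defined a map from the braid group to the silting objects of the derived preprojective algebra of any acyclic quiver, and proved that it is bijective in Dynkin type. Kase \cite{Ka} completed the determination of the Dynkin graphs for which $\La$ is silting-discrete. In the 2-Calabi--Yau category of a Dynkin graph, the braid group acts faithfully \cite{ST,BT}, and the spherical objects and bounded $t$-structures are classified \cite{BDL,HW}.

Much less is known for other graphs. The Coxeter group gives a family of tilting modules \cite{IR,BIRS}. Kimura and Mizuno \cite{KM} classified the \emph{two-term} silting complexes in affine type, and asked whether every silting complex is tilting in all non-Dynkin types. An appendix to their paper, due to Iyama, shows this in affine type. For affine type $\mathbb A$, spherical objects and stability conditions are classified in \cite{IU,IUU}. The method of \cite{AM} does not extend, since it rests on the finiteness of the set of two-term tilting complexes. In this paper we solve the classification problem for all non-Dynkin graphs, affine or wild.

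\subsection{Our results}
Let $\Delta$ be a finite connected non-Dynkin graph without loops; multiple edges are allowed. Let $\La$ be its complete preprojective algebra, and let $\D$ be the derived category of complexes of $\La$-modules with finite dimensional total cohomology. The generator $a_i$ of the braid group $B$ of $\Delta$ acts by $I_i\Lo-$, where $I_i=\La(1-e_i)\La$, and $\Z$ acts by shifts.

A \emph{length heart} is the heart of a bounded $t$-structure on $\D$ in which every object has finite length. The standard example is the category $\mod\La$ of finite dimensional modules.

\begin{theorem}[Theorem \ref{hearts}]\label{main1}
The group $B\times\Z$ acts freely and transitively on the set of length hearts of $\D$.
\end{theorem}

From this we deduce our main result.

\begin{theorem}[Theorem \ref{silting}, Corollary \ref{morita}]\label{main2}
Let $\silt\La$ be the set of isomorphism classes of basic silting complexes in $\Kb(\proj\La)$. There is a bijection
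\[B\times\Z\longrightarrow\silt\La,\qquad(\beta,k)\mapsto\beta\La[k].\]
In particular, every silting complex is tilting, and every ring derived equivalent to $\La$ is Morita equivalent to $\La$.
\end{theorem}

Together with \cite{AM}, this classifies the tilting complexes over the complete preprojective algebra of every connected graph without loops. The same tools apply to a single object.

\begin{theorem}[Theorem \ref{bricks}]\label{main3}
Every spherical object of $\D$ lies in the $B$-orbit of a simple $\La$-module.
\end{theorem}

For all affine graphs, we also show that every stability condition on $\D$ has, after a rotation, a heart in the orbit of $\mod\La$ (Corollary \ref{stab}). We do not prove this for wild graphs.

The proof of Theorem \ref{main1} is a Morse-theoretic argument, in the sense of \cite{BB}, on the poset of cosets of finite type parabolic subgroups of $B$. The strategy comes from OpenAI's proof of the $K(\pi,1)$ conjecture for Artin groups \cite{O1}. We owe to it the idea of measuring a coset by the harmonic extension of a layer of a complex, and of excluding unwanted local minima by self-extensions. No result of \cite{O1} is used. We claim no novelty for the contractibility of the poset, which is a by-product, and freeness of the action is close to the subject of \cite{O1,O2}. Our contribution is transitivity: we construct a height function for an \emph{arbitrary} length heart, which is not known beforehand to come from a braid. We also borrow a spectral sequence argument from \cite{IU}, polytopes of submodules from \cite{BKT}, and a maximality argument from \cite{HW}.

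The paper is arranged as follows. Section 2 collects facts on preprojective algebras, braid groups and harmonic vectors. Section 3 studies the top cohomology of a complex without negative self-extensions. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections 4, 5 and 6, respectively.

\begin{notation}
We work over an algebraically closed field $K$, with left modules, and $D=\Hom_K(-,K)$. We write $\hom$ and $\ext^1$ for the dimensions of $\Hom$ and $\Ext^1$. The symbols $H^k$, $\tau_{<k}$, $\D^{\le k}$ and $\D^{[k,l]}$ refer to the standard $t$-structure. A poset is identified with its order complex.
\end{notation}

\section{Basic properties of preprojective algebras of non-Dynkin type}

This section fixes the set-up and proves two elementary lemmas.

\subsection{Preprojective algebras}
Let $\Delta_0$ be the vertex set of $\Delta$, let $n=|\Delta_0|$, and let $m_{ij}$ be the number of edges between $i$ and $j$. Choose an orientation of $\Delta$ and add a reverse arrow $\gamma^*$ for each arrow $\gamma$. Then $\La$ is the completion, at the arrow ideal, of the path algebra of this double quiver modulo $\sum_\gamma(\gamma\gamma^*-\gamma^*\gamma)$. Its simple modules are $S_i=\La/I_i$.

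The braid group $B$ has generators $a_i$ $(i\in\Delta_0)$ and relations $a_ia_j=a_ja_i$ if $m_{ij}=0$, and $a_ia_ja_i=a_ja_ia_j$ if $m_{ij}=1$. The Coxeter group $W$ is its quotient by the relations $a_i^2=1$, and $s_i$ is the image of $a_i$. For a reduced expression $w=s_{i_1}\cdots s_{i_k}$, put $a_w=a_{i_1}\cdots a_{i_k}$ and $I_w=I_{i_1}\cdots I_{i_k}$. We use the following known results.

\begin{theorem}[{\cite[Section III.1]{BIRS}, \cite{KM}}]\label{known}
\begin{itemize}
\item[(a)] The algebra $\La$ is infinite dimensional and semiperfect, and $\Kb(\proj\La)$ is Krull--Schmidt. There are minimal projective resolutions
\[0\to\La e_i\to\textstyle\bigoplus_j(\La e_j)^{m_{ij}}\to\La e_i\to S_i\to0,\]
and similarly for right modules.
\item[(b)] We have $\Hom(X,Y)\cong D\Hom(Y,X[2])$ for $X,Y\in\D$.
\item[(c)] The ideal $I_w$ depends only on $w$ and has finite codimension. It is a tilting module of projective dimension at most one on both sides, with endomorphism ring $\La$. For a reduced expression, $I_w\cong I_{i_1}\Lo\cdots\Lo I_{i_k}$ as bimodules.
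\end{itemize}
\end{theorem}

Thus $B$ acts, by autoequivalences up to isomorphism, on $\Kb(\proj\La)$ and on $\D$. The elements $a_w$ and $a_w^{-1}$ act as $I_w\Lo-$ and $\RHom_\La(I_w,-)$.

Let $V=K_0(\D)\otimes\mathbb R$, with basis $\alpha_i=[S_i]$. The Euler form is symmetric, with $(\alpha_i,\alpha_j)=2\delta_{ij}-m_{ij}$. We write $(X,Y)$ for $([X],[Y])$. For modules we have
\begin{equation}\label{euler}
(M,N)=\hom(M,N)+\hom(N,M)-\ext^1(M,N).
\end{equation}
Since $\Delta$ is connected, $\D$ is not a product of two non-zero triangulated subcategories.

For $J\subseteq\Delta_0$, let $B_J$, $W_J$ and $V_J$ be generated by the $a_j$, $s_j$ and $\alpha_j$ with $j\in J$. A \emph{$J$-module} is a module $M\in\mod\La$ with $[M]\in V_J$. An object $X$ is \emph{$J$-orthogonal} if $\Hom(S_j,X[k])=0$ for all $j\in J$ and $k\in\Z$.

\begin{lemma}\label{basic}
Let $X\in\D$.
\begin{itemize}
\item[(a)] The element $a_i$ acts on $V$ as $s_i(x)=x-(x,\alpha_i)\alpha_i$, and $a_iS_i\cong S_i[1]$.
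\item[(b)] We have $a_w\D^{[k,l]}\subseteq\D^{[k-1,l]}$ and $a_w^{-1}\D^{[k,l]}\subseteq\D^{[k,l+1]}$. If $X\in\D^{\le b}$, then $H^b(a_wX)\cong I_w\otimes_\La H^b(X)$.
\item[(c)] For $\beta\in B_J$, we have $[H^k(\beta X)]-[H^k(X)]\in V_J$ for all $k$. If $X$ is $J$-orthogonal, then $\beta X\cong X$.
\item[(d)] Let $X\in\D^{\le b}$. Then $a_i^{-1}X\in\D^{\le b}$ if and only if $\Hom(H^b(X),S_i)=0$. If this holds for all $i\in J$, then $a_w^{-1}X\in\D^{\le b}$ for all $w\in W_J$.
\item[(e)] For every $\beta\in B$, the module $H^0(\beta\La)$ is infinite dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) follows from Theorem \ref{known}(c). There are triangles
\[a_wX\to X\to(\La/I_w)\Lo X\to,\qquad \RHom(\La/I_w,X)\to X\to a_w^{-1}X\to.\]
For $w=s_i$, these and the resolution of $S_i$ give (a) and (c). For $X\in\D^{\le b}$, the second triangle gives
\[H^{b+1}(a_w^{-1}X)\cong\Hom(\La/I_w,X[b+2])\cong D\Hom(H^b(X),\La/I_w).\]
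This proves (d), because $\La/I_w$ is a $J$-module for $w\in W_J$. Finally, for $Y\in\Kb(\proj\La)$ the cone of $a_iY\to Y$ lies in $\D$, which gives (e).
\end{proof}

\subsection{Braid groups}
We call $J\subseteq\Delta_0$ \emph{Dynkin} if the full subgraph on $J$ is a possibly empty disjoint union of ADE graphs. In this case $B_J$ is the braid group of that subgraph \cite{L}. Let $B_J^+$ be its positive monoid, and put $\delta_J=a_{w_J}$, where $w_J$ is the longest element of $W_J$. We order each coset $B_J\beta$ by setting $u\le v$ if $vu^{-1}\in B_J^+$. The following facts are classical \cite{BS,D}.

\begin{itemize}
\item[(G1)] The coset is a lattice with finite intervals. The meet of $a_i^{-1}c$ and $a_j^{-1}c$ is $\delta_{\{i,j\}}^{-1}c$.
\item[(G2)] The map $c\mapsto\delta_Jc$ is an order automorphism, and $[c,\delta_Jc]=\{a_wc\mid w\in W_J\}$. Moreover, $a_wa_j\le\delta_J$ if and only if $\ell(ws_j)>\ell(w)$.
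\item[(G3)] For $J'\subseteq J$, each coset $B_{J'}\gamma\subseteq B_J\beta$ is closed under meets, and contains $[u,v]$ whenever it contains $u$ and $v$.
\end{itemize}

\subsection{Harmonic vectors}
We order $V$ coordinatewise and put $|x|=\sum_ix_i$. A vector $x$ is \emph{subharmonic on $J$} if $(x,\alpha_j)\le0$ for all $j\in J$, and \emph{harmonic on $J$} if equality always holds. \emph{Subharmonic} alone means subharmonic on $\Delta_0$.

Let $J$ be Dynkin. The form is positive definite on $V_J$, so there is a unique vector $p_J(x)\in x+V_J$ which is harmonic on $J$. It is fixed by $W_J$. The inverse Cartan matrix of $J$ has non-negative entries, which gives the \emph{maximum principle}: if $x$ is subharmonic on $J$, $x'$ is harmonic on $J$, and $x\le x'$ outside $J$, then $x\le x'$. In particular, $p_J(x)\ge0$ for $x\ge0$. As $x$ runs over the non-negative integral vectors and $J$ over the Dynkin subsets, the numbers $|p_J(x)|$ have bounded denominators. Hence they form a well-ordered set.

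We also use the following consequence of the Perron--Frobenius theorem.
\begin{itemize}
\item[(PF)] Let $G$ be an irreducible symmetric integer matrix with non-positive off-diagonal entries. If $G$ is not positive definite, then $Gd\le0$ for some vector $d$ of positive integers.
\end{itemize}

\begin{lemma}\label{obstacle}
Let $J$ be Dynkin, let $y\ge0$ be harmonic on $J$, and let $\cU$ be the poset of Dynkin sets $J'\supsetneq J$ with $|p_{J'}(y)|<|y|$. If $y$ is subharmonic, then $\cU$ is empty. Otherwise $\cU$ is contractible.
\end{lemma}

\begin{proof}
The first claim follows from the maximum principle.

For any set $E$ with $J\subseteq E\subseteq\Delta_0$, let $g=g_E$ be the coordinatewise supremum of the vectors $u\le y$ which are subharmonic on $E$. Then $0\le g\le y$, the vector $g$ is subharmonic on $E$, and $g=y$ outside $E$. Put
\[E^\circ=J\cup\{i\mid g_i<y_i\}\subseteq E.\]
The vector $g$ is harmonic on $E^\circ$. Indeed, if $g_i<y_i$ and $(g,\alpha_i)<0$, we could increase $g_i$. If $i\in J$ and $g_i=y_i$, then $(g,\alpha_i)\ge(y,\alpha_i)=0$.

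We claim that $E^\circ$ is Dynkin. Suppose that it has a non-Dynkin component $E'$. The vector $y-g\ge0$ is harmonic on $J$ and positive on $E'\setminus J\ne\emptyset$. If it vanishes at a vertex of $J$, it vanishes at all neighbours of that vertex. Hence it is positive on $E'$. By (PF) there is a subharmonic vector $d\ge0$ with support $E'$. Then $g+\varepsilon d$, for small $\varepsilon>0$, contradicts the definition of $g$.

Therefore $g_E=p_{E^\circ}(y)$, and $E^\circ\in\cU$ whenever $g_E\ne y$. The map $E\mapsto E^\circ$ preserves inclusions. If $y$ is not subharmonic, then $\Delta_0^\circ\in\cU$. If $J'\in\cU$, then $g_{J'}\le p_{J'}(y)$ by the maximum principle, so $J'^\circ\in\cU$. The inclusions $J'\supseteq J'^\circ\subseteq\Delta_0^\circ$ now contract $\cU$ to a point.
\end{proof}

\section{Semibrick complexes and Weyl groups}

Throughout this section $J$ is a Dynkin subset. We encode the effect of $W_J$ on a module in a convex function. Then we show, in Proposition \ref{obstruction}, how the absence of negative self-extensions restricts this function.

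Let $\omega_s$ $(s\in J)$ be the basis of $V_J$ with $(\omega_s,v)=v_s$ for $v\in V_J$. The \emph{Coxeter fan} of $V_J$ consists of the cones spanned by $\{w^{-1}\omega_s\mid s\in J\setminus J'\}$, one for each coset $W_{J'}w\subseteq W_J$.

\begin{definition}
For $U\in\mod\La$, write $[U]=y+z$ with $y=p_J([U])$ and $z\in V_J$. Define a convex function on $V_J$ and a convex cone by
\begin{align*}
F_U(\theta)&=\max\{(\theta,z-[N])\mid N\subseteq U\text{ is a $J$-submodule}\},\\
\Theta_U&=\{\theta\in V_J\mid F_U(\theta)\le0\}.
\end{align*}
Let $J_U\subseteq J$ be the support of the largest $J$-submodule of $U$.
\end{definition}

\begin{lemma}\label{convex}
\begin{itemize}
\item[(a)] The function $F_U$ is linear on each cone of the Coxeter fan, and $F_U(w^{-1}\omega_s)=[I_w\otimes_\La U]_s-y_s$ for $w\in W_J$ and $s\in J$.
\item[(b)] If $J_U=\emptyset$, then $a_wU$ is a module for all $w\in W_J$. If $U$ is a $J$-module, then $H^0(\delta_JU)=0$. Moreover, $\delta_J(\bigoplus_{j\in J}S_j)\cong\bigoplus_{j\in J}S_j[1]$.
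\item[(c)] Let $j\in J$ with $\Hom(U,S_j)=0$. If $(\theta,\alpha_j)\le0$, then $F_U(s_j\theta)\le F_U(\theta)$.
\item[(d)] Assume $\Theta_U=-\Theta_U$. Then $\Theta_U$ is orthogonal to $z$ and to $V_{J_U}$. Moreover, $z_j>0$ for $j\in J_U$, and $z_j=0$ for $j\notin J_U$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For a $J$-submodule $N\subseteq U$ and $w\in W_J$, Lemma \ref{basic} gives
\[[I_w\otimes U]\ \ge\ [I_w\otimes(U/N)]\ \ge\ w[U/N]\ =\ y+w(z-[N]).\]
It suffices to find $N$ for which the two ends are equal. Put $M=H^{-1}(a_wU)$, which is a $J$-module. In the triangle
\[a_w^{-1}M[1]\to U\to a_w^{-1}(I_w\otimes U)\to\]
the first term lies in $\D^{[-1,0]}$ and the third in $\D^{[0,1]}$. Hence both are modules. So $N=a_w^{-1}M[1]$ is a $J$-submodule of $U$ with $w[U/N]=[I_w\otimes U]$.

(b) If $J_U=\emptyset$, then $N=0$ above, so $M=0$. If $U$ is a $J$-module, then $[I_{w_J}\otimes U]=w_J[U/N]\le0$. The last claim follows, since $-w_J$ permutes the $\alpha_j$ with $j\in J$.

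(c) Put $t=-(\theta,\alpha_j)\ge0$. Given $N$, let $N'/N\cong S_j^m$ be the $S_j$-part of the socle of $U/N$. Since $\Hom(U/N,S_j)=0$, formula \eqref{euler} gives $(\alpha_j,z-[N])=(S_j,U/N)\le m$. Hence
\[(s_j\theta,z-[N])\le(\theta,z-[N])+tm=(\theta,z-[N']).\]

(d) If $\pm\theta\in\Theta_U$, then $(\theta,z-[N])=0$ for all $N$. Letting $N$ run through a composition series of the largest $J$-submodule gives the first claim. For $j\in J_U$ it follows that $\omega_j\notin\Theta_U$, that is, $z_j=F_U(\omega_j)>0$. For $j\in J\setminus J_U$ we have $F_U(\pm\omega_j)=\pm z_j$. So one of $\pm\omega_j$ lies in $\Theta_U$, and $z_j=0$.
\end{proof}

\begin{definition}
A non-zero object $X\in\D$ is a \emph{semibrick complex} if $\Hom(X,X[k])=0$ for $k<0$ and $\End(X)$ is semisimple. It is a \emph{brick complex} if moreover $\End(X)=K$.
\end{definition}

In the rest of this section, $X$ is a semibrick complex, $b$ is the largest integer with $H^b(X)\ne0$, and $U=H^b(X)$.

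\begin{lemma}\label{layers}
\begin{itemize}
\item[(a)] We have $\Ext^1(H^k(X),H^l(X))=0$ for $k\ne l$.
\item[(b)] If $[U]$ is subharmonic, then $X\cong U[-b]\oplus\tau_{<b}X$, and there are no non-zero morphisms of any degree between the two summands.
\item[(c)] Suppose that $H^k(X)$ is $\{j\}$-orthogonal for all $k<l$, and that $\Hom(S_j,H^l(X'))\ne0$ for an indecomposable summand $X'$ of $X$. Then $\Hom(S_j[-l],X')\ne0$. If also $\Hom(U,S_j)\ne0$, then $l=b$ and $X'\cong S_j[-b]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider the spectral sequence
\[E_2^{p,q}=\textstyle\bigoplus_k\Ext^p(H^k(X),H^{k+q}(X))\ \Longrightarrow\ \Hom(X,X[p+q]).\]
It is concentrated in $0\le p\le2$, so $E_2^{1,q}=E_\infty^{1,q}$. This vanishes for $q\le-2$. For $q=-1$, it is a subquotient of the ideal of endomorphisms of $X$ which induce zero on cohomology. That ideal contains no non-zero idempotent, so it is zero. The case $q>0$ follows from Theorem \ref{known}(b).

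(b) For $A=H^l(X)$ with $l<b$, part (a) gives $\hom(A,U)+\hom(U,A)=(A,U)\le0$. Hence all extension groups between $A$ and $U$ vanish, and the claim follows.

(c) Since $\tau_{<l}X'$ is $\{j\}$-orthogonal, an inclusion $S_j\to H^l(X')$ lifts to a morphism $S_j[-l]\to X'$. Given a surjection $U\to S_j$, the composite
\[X\to U[-b]\to S_j[-b]\to X'[l-b]\]
is non-zero on $H^b$. Hence $l=b$. As $\End(X)$ is semisimple, the composite is a split epimorphism. So $X'$ is a summand of $S_j[-b]$.
\end{proof}

\begin{proposition}\label{obstruction}
Assume that $y=p_J([U])$ is subharmonic, that $\Theta_U=-\Theta_U$, and that $J_U\ne\emptyset$. Let $l$ be the least integer such that $H^l(X)$ is not $J_U$-orthogonal. Then $\Hom(S_j,H^l(X))\ne0$ for some $j\in J_U$.
\end{proposition}

\begin{proof}
The socle of $U$ contains some $S_j$ with $j\in J_U$. So $l$ exists, and the claim is clear if $l=b$.

Suppose that $l<b$ and that the claim fails for $A=H^l(X)$. Every $J$-submodule $N\subseteq U$ is a $J_U$-module, so $\Hom(N,A)=0$. By \eqref{euler} and Lemma \ref{layers}(a),
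\begin{equation}\label{chain}
(A,N)\le\hom(A,N)\le\hom(A,U)\le(A,U)=([A],y)+([A],z)\le([A],z).
\end{equation}
Let $\theta\in V_J$ satisfy $(\theta,v)=-([A],v)$ for all $v\in V_J$. Then \eqref{chain} says that $\theta\in\Theta_U$. By Lemma \ref{convex}(d), both ends of \eqref{chain} are zero. Therefore $\Hom(A,N)=0$, and \eqref{euler} gives $\Ext^1(A,N)=0$. Also $\Ext^2(A,N)\cong D\Hom(N,A)=0$.

Thus $\RHom(A,N)=0$ for every $J$-submodule $N$ of $U$. Each $S_j$ with $j\in J_U$ is the quotient of two such submodules. Hence $A$ is $J_U$-orthogonal, a contradiction.
\end{proof}

\section{Length hearts and braid groups}

This section is devoted to the following theorem.

\begin{theorem}\label{hearts}
For every length heart $\cH$ of $\D$, there is a unique pair $(\beta,k)\in B\times\Z$ such that $\beta\cH=(\mod\La)[k]$.
\end{theorem}

Fix $\cH$. The classes of its simple objects form a basis of $K_0(\D)$, so there are $n$ of them, say $X_1,\dots,X_n$. For $m\ne m'$, Theorem \ref{known}(b) shows that $\Hom(X_m,X_{m'}[k])$ vanishes unless $k=1$. Hence the matrix with entries $(X_m,X_{m'})$ has non-positive off-diagonal entries. It is irreducible because $\D$ is not a product, and it is not positive definite because $\Delta$ is not Dynkin. By (PF) there are positive integers $d_m$ such that
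\begin{equation}\label{weights}
X:=\textstyle\bigoplus_mX_m^{d_m}\quad\text{satisfies}\quad(X,X_m)\le0\ \text{ for all }m.
\end{equation}
For every $\beta\in B$, the object $\beta X$ is a semibrick complex which generates $\D$ as a thick subcategory.

Let $\mathcal A$ be the aisle of $\cH$, that is, the extension closure of the $X_m[k]$ with $k\ge0$. Thus $\beta X\in\D^{\le b}$ implies $\beta\mathcal A\subseteq\D^{\le b}$.

\begin{lemma}\label{critical}
Let $U=H^b(\beta X)$ be the highest non-zero cohomology of $\beta X$.
\begin{itemize}
\item[(a)] The vector $[U]$ is subharmonic if and only if $\beta\cH=(\mod\La)[-b]$.
\item[(b)] Let $J\ne\emptyset$ be Dynkin, with $p_J([U])$ subharmonic and $\Theta_U=-\Theta_U$. Then $\Hom(U,S_j)=0$ for some $j\in J_U$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $[U]$ is subharmonic. Since $\beta X$ generates $\D$, which is not a product, Lemma \ref{layers}(b) gives $\beta X\cong U[-b]$. Hence $\beta\cH\subseteq(\mod\La)[-b]$, and nested hearts of bounded $t$-structures are equal. The converse follows from \eqref{weights}.

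(b) Suppose first that $J_U=\emptyset$. Then $z=0$ by Lemma \ref{convex}(d), so $[U]$ is subharmonic. By (a), $U$ is semisimple and contains every $S_i$. This gives $J_U=J\neq\emptyset$, a contradiction.

So $J_U\ne\emptyset$. Suppose that $\Hom(U,S_j)\ne0$ for all $j\in J_U$. By Proposition \ref{obstruction} and Lemma \ref{layers}(c), the modules $H^k(\beta X)$ with $k<b$ are $J_U$-orthogonal. Lemma \ref{layers}(c) also shows that if $H^b(\beta X_m)$ has a non-zero $J$-submodule, then $\beta X_m[b]$ is a simple module. Consequently each $S_j$ with $j\in J_U$ is of the form $\beta X_m[b]$, and
\[(z,\alpha_j)=(U,S_j)=(\beta X[b],\beta X_m[b])=(X,X_m)\le0.\]
By Lemma \ref{convex}(d), $z$ is a non-zero non-negative vector in $V_{J_U}$. Hence $0<(z,z)\le0$, a contradiction.
\end{proof}

\subsection{Heights}
Let $\cP$ be the poset of cosets $B_J\beta$ with $J$ Dynkin, ordered by inclusion. It is connected, since $\beta$ and $a_i\beta$ both lie in $B_{\{i\}}\beta$. For $R=B_J\beta\in\cP$, define
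\begin{align*}
b(R)&=\max\{k\mid H^k(\beta X)\text{ is not a $J$-module}\},\\
y(R)&=p_J([H^{b(R)}(\beta X)]).
\end{align*}
The maximum exists because $\beta X$ generates $\D$ and $J\ne\Delta_0$. By Lemma \ref{basic}(c), both are independent of the representative $\beta$. The \emph{height} of $R$ is the triple
\[h(R)=(b(R),\,|y(R)|,\,|J|),\]
and heights are ordered lexicographically. Distinct comparable cosets have distinct heights.

\begin{lemma}\label{wellorder}
Every $R\in\cP$ contains an element $c$ with $cX\in\D^{\le b(R)}$. The set of heights is well-ordered.
\end{lemma}

\begin{proof}
If the highest non-zero cohomology of $\beta X$ is a $J$-module, then applying $\delta_J$ lowers the top degree, by Lemma \ref{convex}(b). This proves the first claim.

For the second, it suffices to bound $b=b(R)$ from below. Choose $r$ with $\D^{\le r}\subseteq\mathcal A$. For $c$ as above we have $c\D^{\le r}\subseteq\D^{\le b}$. Taking right orthogonals and shifting gives $\D^{>b-r}\subseteq c\D^{>0}$. Hence $\Hom(c\La,S_i[-k])=0$ for all $i$ and all $k>b-r$. So the minimal complex of projectives representing $c\La$ lies in degrees at most $b-r$. Lemma \ref{basic}(e) gives $b\ge r$.
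\end{proof}

\subsection{The cosets contained in a given coset}
In this subsection we fix $R=B_J\beta\in\cP$ with $J\ne\emptyset$. Put $b=b(R)$, $y=y(R)$ and $\delta=\delta_J$. For $Z\in\D$, let
\[C(Z)=\{c\in R\mid cZ\in\D^{\le b}\},\qquad C=C(X).\]
These sets are upward closed, and $C\ne\emptyset$ by Lemma \ref{wellorder}.

\begin{lemma}\label{least}
Each $C(Z)$ is closed under meets, and $C$ has a least element $c_0$.
\end{lemma}

\begin{proof}
Let $c,c'\in C(Z)$, and let $C'$ be the set of elements of $C(Z)$ which are at least $c\wedge c'$. Consider the steps $u\to a_i^{-1}u$ within $C'$. There is no infinite sequence of steps. If both $a_i^{-1}u$ and $a_j^{-1}u$ lie in $C'$, then so does their meet $\delta_{\{i,j\}}^{-1}u$, by Lemma \ref{basic}(d) and (G1). So the steps are locally confluent. Any two elements of $C'$ are reached by steps from a common upper bound. By Newman's diamond lemma, $C'$ has a least element, and this must be $c\wedge c'$.

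It remains to show that $C$ is bounded below. Choose $k$ so large that $Z=\beta^{-1}(\bigoplus_{j\in J}S_j)[k]$ lies in $\mathcal A$. Then $C\subseteq C(Z)$. By Lemma \ref{convex}(b), the element $u=\delta^{-b-k}\beta$ satisfies $uZ\cong\bigoplus_{j\in J}S_j[-b]$. By Lemma \ref{basic}(d), $u$ is minimal in $C(Z)$. Hence it is the least element of $C(Z)$.
\end{proof}

The following proposition is the main step.

\begin{proposition}\label{lower}
If $y$ is subharmonic, then the poset
\[\cL=\{R'\in\cP\mid R'\subsetneq R,\ h(R')<h(R)\}\]
is contractible.
\end{proposition}

\begin{proof}
(i) We first replace $\cL$ by a smaller poset. A coset $R'=B_{J'}\gamma\subsetneq R$ has $b(R')\ge b$. So it belongs to $\cL$ if and only if $b(R')=b$ and $|y(R')|\le|y|$. When $b(R')=b$, put
\[f_s(R')=[H^b(\gamma X)]_s-y_s\qquad(s\in J\setminus J').\]
Let $\cL^-$ consist of the $R'\subsetneq R$ with $b(R')=b$ and all $f_s(R')\le0$.

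The vectors $y(R')$ and $y$ are harmonic on $J'$ and agree outside $J$. By the maximum principle, $\cL^-\subseteq\cL$, and for $R'\in\cL$ the numbers $f_s(R')$ are not all positive. Hence
\[B_{J'}\gamma\ \mapsto\ B_{J'\cup\{s\,\mid\,f_s(R')>0\}}\,\gamma\]
is an order-preserving retraction $\cL\to\cL^-$ which sends each coset to one containing it. Therefore $\cL\simeq\cL^-$.

(ii) Next we cover $\cL^-$. For $c\in C$, let $\cL_c$ be the set of $R'\in\cL^-$ which meet $[c,\delta c]$. Each $\cL_c$ is upward closed in $\cL^-$, and each $R'\in\cL^-$ meets $C$ by Lemma \ref{wellorder}. So the order complexes of the $\cL_c$ cover that of $\cL^-$.

Enumerate $C=B_J^+c_0$ by non-decreasing length of $cc_0^{-1}$, and let $\cL_{<c}$ be the union of the $\cL_{c'}$ with $c'$ earlier than $c$. It suffices to prove that $\cL_{c_0}$ is contractible, and that $\cL_c\cap\cL_{<c}\hookrightarrow\cL_c$ is a homotopy equivalence for $c\ne c_0$.

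Fix $c\in C$ and put $U=H^b(cX)$, so that $p_J([U])=y$. By Lemma \ref{basic}(d),
\[E:=\{j\in J\mid a_j^{-1}c\in C\}=\{j\in J\mid\Hom(U,S_j)=0\}.\]
This set is empty exactly when $c=c_0$.

(iii) We claim that $R'\in\cL_c$ lies in $\cL_{<c}$ if and only if it meets $[c,\delta a_j^{-1}c]$ for some $j\in E$. If it meets such an interval, then $R'\in\cL_{a_j^{-1}c}\subseteq\cL_{<c}$.

Conversely, take $u\in R'\cap[c,\delta c]$ and $u'\in R'\cap[c',\delta c']$ with $c'$ earlier than $c$. Then $c\wedge c'<c$, and $c\wedge c'\in C$ by Lemma \ref{least}. So $c\wedge c'\le a_j^{-1}c$ for some $j\in E$. Put $v=u\wedge\delta a_j^{-1}c$, which lies in $[c,\delta a_j^{-1}c]$. By (G2),
\[u\wedge u'\le\delta(c\wedge c')\le\delta a_j^{-1}c.\]
Hence $u\wedge u'\le v\le u$, and $v\in R'$ by (G3).

(iv) We now pass to the Coxeter fan. The cosets $R'\subsetneq R$ which meet $[c,\delta c]$ are the $B_{J'}a_wc$ with $w\in W_J$ and $J'\subsetneq J$. They correspond, via $W_{J'}w$ and reversing inclusions, to the non-zero cones of the fan. Each has $b(R')=b$, and Lemma \ref{convex}(a) gives $f_s(R')=F_U(w^{-1}\omega_s)$. So $\cL_c$ is the poset of non-zero cones contained in $\Theta_U$. By (G2), the cosets which meet $[c,\delta a_j^{-1}c]$ correspond to the cones contained in the half-space
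\[V_j^+=\{\theta\in V_J\mid(\theta,\alpha_j)\ge0\}.\]

The function $F_U$ is linear on each cone. Shrinking to zero the coordinates along the rays on which $F_U>0$ therefore deformation retracts $\Theta_U\setminus\{0\}$ onto the union of the cones contained in $\Theta_U$, with the origin removed. This deformation preserves every cone of the fan. By (iii), the inclusion $\cL_c\cap\cL_{<c}\hookrightarrow\cL_c$ is thus homotopy equivalent to
\begin{equation}\label{incl}
\Big(\Theta_U\cap\bigcup_{j\in E}V_j^+\Big)\setminus\{0\}\ \hookrightarrow\ \Theta_U\setminus\{0\}.
\end{equation}

(v) Suppose that $\Theta_U=-\Theta_U$. By Lemma \ref{critical}(b) there is some $j\in E\cap J_U$, so $c\ne c_0$. By Lemma \ref{convex}(d) we have $\Theta_U\subseteq V_j^+$. Hence \eqref{incl} is an equality.

Otherwise, choose $\theta\in\Theta_U$ with $-\theta\notin\Theta_U$. Suppose that $(\theta,\alpha_j)<0$ for some $j\in E$. Lemma \ref{convex}(c) gives $s_j\theta\in\Theta_U$. Applied to $-s_j\theta$, it gives $F_U(-s_j\theta)\ge F_U(-\theta)>0$. So we may replace $\theta$ by $s_j\theta$. This increases $|\theta|$ within a finite orbit, so after finitely many replacements $\theta\in V_j^+$ for all $j\in E$.

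Now $\Theta_U\setminus\{0\}$ is star-shaped about $\theta$, because $-\theta\notin\Theta_U$. If $E\ne\emptyset$, the left-hand side of \eqref{incl} is star-shaped about $\theta$ as well. This proves both statements required in (ii).
\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{hearts}]
Let $R=B_J\beta\in\cP$. Its link among the cosets of smaller height is the join of the poset $\cL$ of those contained in $R$ and the poset $\cU$ of those containing $R$.

For a Dynkin set $J'\supsetneq J$, the vector $p_{J'}(y(R))$ is zero if $b(B_{J'}\beta)<b(R)$, and equals $y(B_{J'}\beta)$ otherwise. As $|y(R)|>0$, the poset $\cU$ is the one in Lemma \ref{obstacle} for $y=y(R)$. There are three cases.
\begin{itemize}
\item If $y(R)$ is not subharmonic, then $\cU$ is contractible, and so is the join.
\item If $y(R)$ is subharmonic and $J\ne\emptyset$, then $\cL$ is contractible by Proposition \ref{lower}, and so is the join.
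\item If $y(R)$ is subharmonic and $J=\emptyset$, then the join is empty. We call such a coset \emph{critical}.
\end{itemize}
By Lemma \ref{critical}(a), $\{\beta\}$ is critical if and only if $\beta\cH$ is a shift of $\mod\La$.

Start from the discrete set of critical cosets, and add the other cosets in order of height, which is possible by Lemma \ref{wellorder}. Cosets of equal height are not adjacent, and a critical coset has no neighbour of smaller height. So each step attaches cones along contractible subcomplexes. By transfinite induction, $\cP$ is homotopy equivalent to the discrete set of critical cosets. Since $\cP$ is non-empty and connected, there is exactly one critical coset.
\end{proof}

The proof shows that $\cP$ is contractible. By \cite{CD}, this is the $K(\pi,1)$ property for $B$, which is a special case of \cite{O1}.

\section{Silting complexes and braid groups}

In this section we transfer Theorem \ref{hearts} to $\Kb(\proj\La)$. Recall that $T\in\Kb(\proj\La)$ is \emph{silting} if it generates $\Kb(\proj\La)$ as a thick subcategory and $\Hom(T,T[k])=0$ for $k>0$. It is \emph{tilting} if this vanishing also holds for $k<0$. We need the following standard observation.

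\begin{lemma}\label{siltheart}
If $T$ is silting, then
\[\cH_T=\{Y\in\D\mid\Hom(T,Y[k])=0\text{ for all }k\ne0\}\]
is a length heart.
\end{lemma}

\begin{proof}
By \cite{Ke}, the functor $\RHom(T,-)$ identifies the derived category of $\La$ with that of a dg algebra $\Gamma$, which we may take to be concentrated in non-positive degrees. An object $Y$ lies in $\D$ if and only if $\bigoplus_k\Hom(P,Y[k])$ is finite dimensional for all $P\in\Kb(\proj\La)$, and it suffices to test $P=T$. So $\D$ corresponds to the dg $\Gamma$-modules with finite dimensional total cohomology. The usual truncations give a bounded $t$-structure on these. Its heart is the category of finite dimensional $H^0(\Gamma)$-modules, and this corresponds to $\cH_T$.
\end{proof}

\begin{theorem}\label{silting}
The map $B\times\Z\to\silt\La$, $(\beta,k)\mapsto\beta\La[k]$, is a bijection.
\end{theorem}

\begin{proof}
Autoequivalences preserve basic silting complexes, so the map is well defined. We have $\cH_{\beta\La[k]}=\beta(\mod\La)[k]$, so it is injective by Theorem \ref{hearts}.

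Let $T$ be a basic silting complex. By Lemma \ref{siltheart} and Theorem \ref{hearts}, there are $\beta$ and $k$ such that $P=\beta T[-k]$ satisfies $\cH_P=\mod\La$. Then $\Hom(P,S_i[l])=0$ for all $i$ and all $l\ne0$. Hence the minimal complex representing $P$ is a projective module in degree zero. It is basic and generates $\Kb(\proj\La)$, so $P\cong\La$. Therefore $T\cong\beta^{-1}\La[k]$.
\end{proof}

\begin{corollary}\label{morita}
\begin{itemize}
\item[(a)] Every basic silting complex $T$ is tilting, and $\End(T)^{\rm op}\cong\La$. Every ring derived equivalent to $\La$ is Morita equivalent to $\La$.
\item[(b)] The quiver of irreducible left mutations on $\silt\La$ is a disjoint union of copies of the Cayley quiver of $B$, indexed by $\Z$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) By Theorem \ref{silting}, $T$ is the image of $\La$ under an autoequivalence. The second claim follows from \cite{R}.

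(b) The resolution of $S_i$ shows that $I_i=a_i\La$ is the left mutation of $\La$ at $\La e_i$. Hence the irreducible left mutations of $\beta\La[k]$ are the complexes $\beta a_i\La[k]$.
\end{proof}

\section{Spherical objects and stability conditions}

We end with two further classifications in $\D$. An object $X$ is \emph{spherical} if $\Hom(X,X[k])$ is one dimensional for $k=0,2$ and zero otherwise.

\begin{theorem}\label{bricks}
Let $X\in\D$ be a brick complex. Then $\beta X\cong M[k]$ for some $\beta\in B$, $k\in\Z$ and a module $M$ which is simple or has subharmonic dimension vector. In particular, every spherical object is isomorphic to $\beta S_i$ for some $\beta\in B$ and $i\in\Delta_0$.
\end{theorem}

\begin{proof}
Choose $a\le b$, with $b-a$ minimal, such that
\[\cO=\{\beta\in B\mid\beta X\in\D^{[a,b]}\}\]
is non-empty. We first show that $a=b$. Suppose that $a<b$.

(i) Choose $\beta\in\cO$ and a Dynkin set $J$ such that $y=p_J([H^b(\beta X)])$ makes the pair $(|y|,|J|)$ lexicographically minimal. By Lemma \ref{obstacle}, $y$ is subharmonic. Since $X$ is indecomposable and $a<b$, Lemma \ref{layers}(b) gives $J\ne\emptyset$. Put $\cO'=\cO\cap B_J\beta$. We have
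\begin{equation}\label{above}
[H^b(\gamma X)]_s>y_s\qquad\text{for all }\gamma\in\cO'\text{ and }s\in J.
\end{equation}
Indeed, otherwise the maximum principle would show that $(\gamma,J\setminus\{s\})$ gives a smaller pair. In particular, $H^b(\gamma X)$ is not $J$-orthogonal. Let $l(\gamma)\le b$ be the least $k$ such that $H^k(\gamma X)$ is not $J$-orthogonal. Replacing $\beta$ by another element of $\cO'$, we may assume that $l=l(\beta)$ is maximal.

(ii) Take $w\in W_J$ of maximal length such that $\gamma=a_w^{-1}\beta$ satisfies $\gamma X\in\D^{\le b}$. By Lemma \ref{basic}(b) and (c), we have $\gamma\in\cO'$ and $\tau_{<l}\gamma X\cong\tau_{<l}\beta X$. Hence $l(\gamma)=l$. We claim that
\begin{equation}\label{nosocle}
\Hom(S_j,H^l(\gamma X))=0\qquad\text{for all }j\in J.
\end{equation}
Suppose that this fails for $j$. As $\gamma X$ is not a shifted simple module, Lemma \ref{layers}(c) gives
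\[\Hom(S_j[-l],\gamma X)\ne0\quad\text{and}\quad\Hom(H^b(\gamma X),S_j)=0.\]
The second condition means that $a_j^{-1}\gamma X\in\D^{\le b}$. By the choice of $w$, we get $\ell(ws_j)<\ell(w)$. Hence $a_wS_j\cong a_{ws_j}S_j[1]$ lies in $\D^{\le-1}$, and its cohomology consists of $J$-modules. So $a_wS_j[-l]$ has no non-zero morphism to $\tau_{<l}\beta X$ or to $\tau_{\ge l}\beta X$, and hence none to $\beta X=a_w\gamma X$. This contradicts the first condition.

(iii) The module $H^a(\gamma X)$ has no non-zero $J$-submodule. This follows from \eqref{nosocle} if $a=l$, and from orthogonality if $a<l$. By Lemma \ref{convex}(b), $a_v\gamma\in\cO'$ for every $v\in W_J$. Put $U=H^b(\gamma X)$. By \eqref{above} and Lemma \ref{convex}(a), we have $\Theta_U=\{0\}$. Then $J_U=J$ by \eqref{above} and Lemma \ref{convex}(d). Now Proposition \ref{obstruction} contradicts \eqref{nosocle}. Therefore $a=b$.

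(iv) Among the modules $M$ such that a shift of $M$ lies in the orbit of $X$, take one of minimal dimension. Suppose that $M$ is not simple and that $(M,S_i)>0$ for some $i$. Since $\End(M)=K$, one of $\Hom(S_i,M)$ and $\Hom(M,S_i)$ is zero. By Lemma \ref{convex}(b) or Lemma \ref{basic}(d), one of $a_i^{\pm1}M$ is a module. Its class $s_i[M]$ is smaller than $[M]$, a contradiction.

Finally, if $X$ is spherical, then $(M,M)=2>0$, so $[M]$ is not subharmonic. Thus $M\cong S_i$ for some $i$, and $S_i[k]\cong a_i^kS_i$.
\end{proof}

We consider stability conditions with the support property: for some norm on $V$, the central charge $Z$ satisfies $\|[Y]\|\le|Z(Y)|$ for every semistable object $Y$.

\begin{corollary}\label{stab}
Let $\Delta$ be affine. Up to rotation and the action of $B$, every stability condition on $\D$ has heart $\mod\La$.
\end{corollary}

\begin{proof}
The form on $K_0(\D)$ is positive semidefinite, with radical $\Z\eta$ for some $\eta$. A stable object $Y$ is a brick complex, so $(Y,Y)\le2$. Hence the classes of stable objects lie in finitely many cosets of $\Z\eta$. If $Z(\eta)=0$, the support property shows that there are only finitely many such classes. Otherwise their phases can accumulate only in the directions of $\pm Z(\eta)$.

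In both cases there is an open interval containing no phase of a stable object. After a rotation, all phases in the heart lie in $[\varepsilon,1-\varepsilon]$ for some $\varepsilon>0$. By the support property, $\operatorname{Im}Z$ is then bounded below by a positive constant on the non-zero objects of the heart. So the heart is a length heart. Now apply Theorem \ref{hearts}, noting that shifts are rotations.
\end{proof}

For $K=\mathbb C$, Bridgeland \cite{Br} showed that $B$ preserves the connected component containing the stability conditions with heart $\mod\La$. Corollary \ref{stab} therefore shows that the stability space of $\D$ is connected for every affine graph. In type $\mathbb A$ this is due to \cite{IUU}.

\end{document}
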